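\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\dv}{div}

\title{Global regularity of two-dimensional incompressible flows\\
with nonlinear viscosity in the whole range $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the space-periodic motion of an incompressible non-Newtonian fluid in
two dimensions, whose stress grows like the $(p-1)$-th power of the strain rate.
For smooth constitutive laws such as that of Carreau, the global regularity of
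large solutions has been known under the restriction $p>4/3$. We prove it for
every $p>1$, with no smallness of the data. For the singular laws of Ostwald--de
Waele, Bingham and Herschel--Bulkley with $1<p\le2$, we prove that the strain
rate is bounded and continuous in space at positive times. The main tool is a
two-dimensional inequality of Kanel' type.
\end{abstract}

\section{Introduction}
We are concerned with the initial value problem for an incompressible fluid with
nonlinear viscosity on the torus $\T^2=(\R/\mathbb Z)^2$:
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\partial_tu+u\cdot\nabla u+\nabla\pi-\dv S(Du)=f,\quad \dv u=0
 &\quad(t>0,\ x\in\T^2),\\[4pt]
u(0,x)=u_0(x)&\quad(x\in\T^2).
\end{array}\right.
\end{equation}
The unknowns are the velocity $u$ and the pressure $\pi$. The strain rate
$Du=(\nabla u+\nabla u^{T})/2$ takes its values in the space $\Sy$ of trace-free
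symmetric $2\times2$ matrices. Throughout, the force $f$ belongs to
$C^\infty([0,\infty)\times\T^2)$, the initial velocity is divergence free, and
both have mean zero in $x$. The stress is
\[
S(E)=\sigma(|E|)\frac{E}{|E|}\qquad(E\in\Sy\setminus\{0\}),
\]
where $\sigma\in C^2(0,\infty)$ is positive and, for some $p>1$ and $c_*,C_*>0$,
\begin{gather}
\sigma'(s)\ge c_*(1+s)^{p-2}\qquad(s>0),\label{S1}\\
\sigma(s)+s\,\sigma'(s)+s^2|\sigma''(s)|\le C_*s^{p-1}\qquad(s\ge1).\label{S2}
\end{gather}
The limit $\sigma_0:=\sigma(0+)\ge0$ is the yield stress. We write
$\Sigma\in S(E)$ if either $E\ne0$ and $\Sigma=S(E)$, or $E=0$, $\Sigma\in\Sy$
and $|\Sigma|\le\sigma_0$. We call $\sigma$ \emph{regular} if it extends to an
odd $C^\infty$ function on $\R$; in this case $S\in C^\infty(\Sy;\Sy)$. The
standard regular example is the Carreau law
\begin{equation}\label{carreau}
\sigma(s)=\mu(1+s^2)^{\frac{p-2}{2}}s\qquad(\mu>0,\ p>1),
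\end{equation}
which is pseudo-plastic for $p<2$ and dilatant for $p>2$. Our assumptions also
admit
\begin{equation}\label{HB}
\sigma(s)=\sigma_0+\mu s^{p-1}\qquad(\sigma_0\ge0,\ \mu>0,\ 1<p\le2),
\end{equation}
that is, the laws of Ostwald--de Waele ($\sigma_0=0$), Bingham ($p=2$) and
Herschel--Bulkley.

By a \emph{global solution} of \eqref{eq} we mean a divergence-free $u$ of mean
zero with $u(0)=u_0$, for which there is a stress $\Sigma\in S(Du)$ a.e.\ such
that, for all $0<\tau<T$,
\[
u\in C([0,T];L^2)\cap L^\infty(0,T;H^1)\cap L^2(0,T;W^{1,4}),\qquad
\partial_tu,\ \Sigma\in L^2(\tau,T;L^2),
\]
and such that \eqref{eq}, with $\Sigma$ in place of $S(Du)$ and some $\pi$, holds
in the sense of distributions for $t>0$. Our first result concerns regular laws.

\begin{theorem}\label{T1}
Let $\sigma$ be regular and satisfy \eqref{S1}, \eqref{S2} with some $p>1$. For
every $u_0\in H^1$, the problem \eqref{eq} has a unique global solution, and
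\[
u\in C^\infty\big((0,\infty)\times\T^2\big).
\]
If $u_0\in C^\infty$, then $u\in C^\infty([0,\infty)\times\T^2)$. If $f=0$, then
$\|u(t)\|_{H^k}$ tends to zero exponentially as $t\to\infty$ for every $k$.
\end{theorem}

Our bound for $Du$ uses no smoothness of $S$ at the origin, and so we also
obtain the following.

\begin{theorem}\label{T2}
Let $\sigma$ satisfy \eqref{S1}, \eqref{S2} with some $p>1$. For every
$u_0\in H^1$, the problem \eqref{eq} has a unique global solution. For all
$0<\tau<T$ it satisfies
\begin{equation}\label{class}
\left\{\begin{array}{l}
Du,\ \Sigma\in L^\infty\big((\tau,T)\times\T^2\big),\qquad u\in L^\infty(\tau,T;H^2),\\[4pt]
\partial_tu\in L^\infty(\tau,T;L^2)\cap L^2(\tau,T;H^1),
\end{array}\right.
\end{equation}
and $Du(t,\cdot)$ is continuous on $\T^2$ for every $t>0$.
\end{theorem}

The mathematical study of \eqref{eq} goes back to Ladyzhenskaya \cite{La}. For
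the two-dimensional periodic problem with \eqref{carreau}, global solutions with
bounded enstrophy exist for all $p>1$; see M\'alek--Ne\v cas--Rokyta--R\r
u\v zi\v cka \cite{MNRR}. Classical solutions exist for a short time
(Bothe--Pr\"uss \cite{BP}), so the question is whether the strain rate can blow
up. The closest earlier result is that of Kaplick\'y--M\'alek--Star\'a
\cite{KMS}. Developing a method of Ne\v cas--\v Sver\'ak \cite{NS}, they proved
the global H\"older continuity of $\nabla u$ for non-degenerate laws under the
condition $p>4/3$. For the no-slip condition and $2\le p<4$, see Kaplick\'y
\cite{Kap}. Diening--Kaplick\'y--Schwarzacher \cite{DKS} obtained Campanato and
BMO estimates for the stationary planar system, including degenerate laws. For the
evolution problem these estimates turn a bound of $\partial_tu$ in
$L^\infty(0,T;L^2)$ into a BMO bound for the stress, which just fails to give
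boundedness. For fluids with a yield stress we refer to Duvaut--Lions \cite{DL},
and for the stationary regularity theory to Fuchs--Seregin \cite{FS}.

As far as we know, Theorem \ref{T1} is new for $1<p\le4/3$. Together with the
known range, this exhausts the exponents for which \eqref{carreau} is increasing
and unbounded. We also know of no earlier proof that the strain rate is bounded
for large unsteady flows with the singular laws \eqref{HB}; these include Glen's
law for ice, where $p=4/3$. We do not treat boundaries, nor the pure power law
with $p>2$, which violates \eqref{S1}. In Theorem \ref{T2} we do not claim a
H\"older modulus for $Du$.

Our strategy is the one by which Matsumura--Yoshida \cite{MY} handled a
one-dimensional scalar conservation law with pseudo-plastic viscosity. Let $M$ be
the unknown maximum of the strain rate. They bound the higher energies by powers
of $M$, and then bound a larger power of $M$ by these energies, through an
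inequality in the manner of Kanel' \cite{Kan}. The first step carries over to
\eqref{eq}. For $p\le2$ it gives
\begin{equation}\label{idea1}
\sup_t\|\nabla Du\|_{2}^2+M^{2-p}\int\|\partial_tDu\|_{2}^2\dd t\le C M^{2(2-p)}.
\end{equation}
The second step rests on integration along the $x$-axis, and it fails in two
dimensions, where $H^1\not\subset L^\infty$. We integrate instead with respect to
the radius $r$ of a mollifier. If the stress is linearized at the mollified
strain rate, the equation shows that the $r$-derivative of the latter is
\emph{quadratic} in the oscillation of $Du$ at scale $r$. The squared
oscillations are integrable with respect to $\mathrm dr/r$, and their integral is
controlled by the left side of \eqref{idea1}. Up to terms of lower order, this
yields $M^2\le CM^{2(2-p)}$, which bounds $M$ precisely when $p>1$.

Freezing coefficients at a mollified value is the idea of Bony's
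paralinearization \cite{Bo}, and the passage from a quadratic term to a uniform
bound is reminiscent of Wente's inequality \cite{We}. The energy identities of
Section 4 are those of \cite{MNRR,KMS}, and Section 6 uses the argument of Meyers
\cite{Me}, as do \cite{NS,KMS}. The new ingredient is Lemma \ref{kanel}.

The plan is as follows. Section 2 collects three elementary lemmas. In Section 3
we state the local existence and the {\it a priori} estimates, and deduce the
theorems from them. The estimates are proved in three stages: the energy bounds
in Section 4, the bound for the strain rate in Section 5, and the bounds for
higher derivatives in Section 6.

\smallskip
{\bf Some Notation.}\quad
We write $\|\cdot\|_q$ for the norm of $L^q(\T^2)$, and integrals without a
domain are taken over $\T^2$. Functions on $\T^2$ are identified with periodic
functions on $\R^2$, and $*$ denotes convolution on $\R^2$. The Helmholtz
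projection onto divergence-free fields of mean zero is denoted by $\PP$. For such
a field $v$ we have $2\dv Dv=\Delta v$, $2\|Dv\|_2^2=\|\nabla v\|_2^2$, and the
Korn inequality $\|\nabla v\|_q\le C_q\|Dv\|_q$ for $1<q<\infty$. Unless stated
otherwise, the positive constants $c$ and $C$ depend only on $p,c_*,C_*$.
Finally,
\[
\beta:=\max\{2-p,\,0\}\in[0,1).
\]

\section{Preliminaries}
We begin with the stress. The map $S$ is of class $C^2$ on $\Sy\setminus\{0\}$.
Its derivative $S'(E)$ is a symmetric linear map of $\Sy$, with eigenvalues
$\sigma'(|E|)$ and $\sigma(|E|)/|E|$.

\begin{lemma}\label{stress}
Assume \eqref{S1} and \eqref{S2}.

\noindent{\rm(1)} $S'(E)\ge c(1+|E|)^{p-2}\ge c(1+|E|)^{-1}$ for $E\ne0$, and
also for $E=0$ if $\sigma$ is regular.

\noindent{\rm(2)} If $\Sigma_i\in S(E_i)$ for $i=1,2$, then
\[
(\Sigma_1-\Sigma_2):(E_1-E_2)\ge c\,(1+|E_1|+|E_2|)^{-1}|E_1-E_2|^2.
\]

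\noindent{\rm(3)} If $M\ge4$, $M/2\le|E|\le3M/2$, $|F|\le M$ and
$\Sigma\in S(F)$, then
\[
cM^{p-2}\le S'(E)\le CM^{p-2},\qquad
|\Sigma-S(E)-S'(E)(F-E)|\le CM^{p-3}|F-E|^2.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{stress}]
Integration of \eqref{S1} gives $\sigma(s)-\sigma_0\ge cs(1+s)^{p-2}$, which
proves (1). The graph $S$ is the sum of the subdifferential of $\sigma_0|E|$,
which is monotone, and of the continuous map associated with $\sigma-\sigma_0$,
which satisfies (1). Integrating the derivative of the latter map along the
segment $[E_2,E_1]$, we get (2).

The first assertion of (3) follows from (1) and \eqref{S2}. If $|F-E|\le M/4$,
the segment $[E,F]$ lies in $\{M/4\le|\cdot|\le2M\}$, where $|S''|\le CM^{p-3}$,
and the second assertion is Taylor's formula. If $|F-E|>M/4$, we use
$|\Sigma|\le\sigma(M)$ and bound each of the three terms by
$CM^{p-1}\le CM^{p-3}|F-E|^2$.
\end{proof}

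The next lemma allows us to use a dissipation which degenerates at large strain
rates.

\begin{lemma}\label{sob}
Let $A\in L^2$ with $A\ge1$, and let $v\in H^1$ be divergence free with mean
zero. Then
\begin{equation}\label{sob1}
\|v\|_4^2\le C\|A\|_2\int A^{-1}|Dv|^2\dd x.
\end{equation}
Moreover, for $u\in W^{1,4}$ and $\theta>0$,
\begin{equation}\label{sob2}
\int|\nabla u||v|^2\dd x\le\theta\|v\|_4^2+C_\theta\|\nabla u\|_2\|\nabla u\|_4^2\|v\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{sob}]
The Sobolev and Korn inequalities give $\|v\|_4\le C\|Dv\|_{4/3}$, and H\"older's
inequality gives $\|Dv\|_{4/3}^2\le\|A\|_2\int A^{-1}|Dv|^2\dd x$. The left side
of \eqref{sob2} is at most
\[
\|\nabla u\|_3\|v\|_3^2\le\|\nabla u\|_3\|v\|_2^{2/3}\|v\|_4^{4/3}.
\]
We conclude by Young's inequality and
$\|\nabla u\|_3^3\le\|\nabla u\|_2\|\nabla u\|_4^2$.
\end{proof}

Fix a real radial Schwartz function $\phi$ on $\R^2$ whose Fourier transform
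satisfies $\hat\phi(\xi)=1$ for $|\xi|\le1/2$ and $\hat\phi(\xi)=0$ for
$|\xi|\ge1$. Put
\[
\phi_r(y)=r^{-2}\phi(y/r),\qquad\rho_r(y)=r^{-2}(1+|y|/r)^{-8}.
\]
Then $|\phi_r|\le C\rho_r$. For $0<r\le1$, the periodization of $\rho_r$ is
bounded by $Cr^{-2}$ and has integral at most $C$. Hence
\begin{equation}\label{young}
\rho_r*|h|\le Cr^{-2/q}\|h\|_q\qquad(h\in L^q(\T^2),\ 1\le q<\infty,\ 0<r\le1).
\end{equation}
Although a function in $H^1(\T^2)$ may be unbounded, its oscillations around any
point are square integrable over the scales.

\begin{lemma}\label{osc}
For $G\in H^1(\T^2)$, $x\in\T^2$ and $0<R\le1$,
\[
\int_0^R\!\int_{\R^2}\rho_r(y)\,|G(x-y)-\phi_r*G(x)|^2\dd y\,\frac{\mathrm dr}{r}
\le C\int_{\R^2}\Big(1+\frac{|y|}{R}\Big)^{-4}|\nabla G(x-y)|^2\dd y.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{osc}]
Put $h(y)=G(x-y)$, and let $B_j$ be the disc of radius $2^jr$ centered at the
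origin. Since $\phi_r$ has integral one, the inner integral on the left is at
most
\[
C\iint\rho_r(y)\rho_r(y')|h(y)-h(y')|^2\dd y\dd y'
\le Cr^{-4}\sum_{j\ge0}2^{-8j}\iint_{B_j\times B_j}|h(y)-h(y')|^2\dd y\dd y'.
\]
Let $h_j$ be the mean of $h$ over $B_j$. By the Sobolev--Poincar\'e inequality in
the plane and the Schwarz inequality,
\[
\int_{B_j}|h-h_j|^2\dd y\le C\Big(\int_{B_j}|\nabla h|\dd y\Big)^2
\le C\,2^jr\int_{B_j}|y||\nabla h|^2\dd y.
\]
The inner integral is therefore bounded by
\[
C\sum_{j\ge0}2^{-5j}\int_{B_j}\frac{|y|}{r}|\nabla h|^2\dd y
\le C\int_{\R^2}\frac{|y|}{r}\Big(1+\frac{|y|}{r}\Big)^{-5}|\nabla h|^2\dd y.
\]
The integral of the last weight with respect to $\mathrm dr/r$ over $(0,R)$
equals $\frac14(1+|y|/R)^{-4}$, and the lemma follows.
\end{proof}

\section{Reformulation of the problem}
After the pressure is eliminated, \eqref{eq} becomes
\begin{equation}\label{P}
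\partial_tu=\PP\big(\dv S(Du)+f-u\cdot\nabla u\big),\qquad u=\PP u.
\end{equation}
We reduce Theorems \ref{T1} and \ref{T2} to two statements about smooth solutions
of \eqref{P} with a regular law.

\begin{theorem}[local existence]\label{local}
Let $\sigma$ be regular and satisfy \eqref{S1}. For any $L,T_0>0$ there is
$t_*>0$ with the following property. If $\tau\in[0,T_0]$ and
$u_\tau=\PP u_\tau\in C^\infty$ satisfies $\|u_\tau\|_{H^3}\le L$, then \eqref{P}
has a smooth solution on $[\tau,\tau+t_*]$ with $u(\tau)=u_\tau$.
\end{theorem}

This is standard (cf.\ \cite{BP}); a short proof is included in Section 6.

\begin{theorem}[{\it a priori} estimates]\label{apriori}
Let $\sigma$ be regular and satisfy \eqref{S1}, \eqref{S2} with $p>1$. Let $u$ be
a smooth solution of \eqref{P} on $[0,T]$ with $\|u(0)\|_{H^1}\le L$, and let
$0<\tau<T\le T_0$. Then
\begin{gather}
\sup_{[0,T]}\|u\|_{H^1}^2+\int_0^T\Big(\|\nabla u\|_4^2+\int S(Du):Du\dd x\Big)\dd t\le C_0,\label{A1}\\
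\sup_{[\tau,T]}\big(\|Du\|_\infty+\|u\|_{H^2}+\|\partial_tu\|_2\big)
+\int_\tau^T\|\nabla\partial_tu\|_2^2\dd t\le C_\tau,\label{A2}\\
\sup_{[\tau,T]}\|u\|_{H^k}\le C_{\tau,k,\sigma}\qquad(k\ge3).\label{A3}
\end{gather}
Here $C_0$ depends only on $L,T_0,f,p,c_*,C_*$. The constants $C_\tau$ and
$C_{\tau,k,\sigma}$ depend in addition on the indicated quantities.
\end{theorem}

We now derive the main theorems from these two results. The continuity of
$Du(t,\cdot)$ is postponed to the end of Section 5.

\smallskip
\emph{Uniqueness.} Let $u_1,u_2$ be two solutions, and put $v=u_1-u_2$ and
$A=1+|Du_1|+|Du_2|$. By Lemma \ref{stress} (2), for almost every $t>0$,
\[
\frac12\ddt\|v\|_2^2+c\int A^{-1}|Dv|^2\dd x\le\int|\nabla u_1||v|^2\dd x.
\]
Since $\|A\|_2$ is bounded on $[0,T]$, Lemma \ref{sob} gives
$\ddt\|v\|_2^2\le C'\|\nabla u_1\|_4^2\|v\|_2^2$ there, with $C'$ depending on
the two solutions. We apply Gronwall's inequality on $[\tau,T]$ and let
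$\tau\to0$ to obtain $v=0$.

\smallskip
\emph{Regular laws and smooth data.} Let $[0,T^*)$ be the maximal interval of
existence of the smooth solution. If $T^*<\infty$, then \eqref{A3} with $k=3$,
$T_0=T^*$ and $\tau=T^*/2$ bounds $\|u(t)\|_{H^3}$ up to $T^*$. Theorem
\ref{local} then continues the solution beyond $T^*$, a contradiction. Hence
$T^*=\infty$.

\smallskip
\emph{The general case.} Choose smooth $u_{0,n}=\PP u_{0,n}$ converging to $u_0$
in $H^1$. If $\sigma$ is regular, put $\sigma_n=\sigma$. Otherwise, let
$\sigma_n$ $(n\ge4)$ be the convolution of the odd extension of $\sigma$ with an
even nonnegative mollifier supported in $[-1/n,1/n]$. The laws $\sigma_n$ are
regular and converge to $\sigma$ locally uniformly on $(0,\infty)$. They satisfy
\eqref{S1}, \eqref{S2} with constants independent of $n$; note that the jump at
the origin contributes a nonnegative term to $\sigma_n'$.

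Let $u_n$ be the corresponding global smooth solutions and $\Sigma_n$ their
stresses. They satisfy \eqref{A1} and \eqref{A2} uniformly in $n$. By \eqref{S2},
$|\Sigma_n|^{p/(p-1)}\le C(1+\Sigma_n:Du_n)$, so $\partial_tu_n$ is bounded in
$L^a(0,T;H^{-3})$ for some $a>1$. By the Arzel\`a--Ascoli theorem and
interpolation, there is a subsequence such that, for all $0<\tau<T$,
\[
u_n\to u\ \text{ in }C([0,T];L^2)\cap C([\tau,T];H^1),\qquad Du_n\to Du\ \text{ a.e.},
\]
and $\Sigma_n\to\Sigma$ weakly-$*$ in $L^\infty((\tau,T)\times\T^2)$. Almost
everywhere on $\{Du\ne0\}$ we have $\Sigma_n\to S(Du)$. Almost everywhere on
$\{Du=0\}$ we have $\limsup_n|\Sigma_n|\le\sigma(s)$ for every $s>0$, and so
$|\Sigma|\le\sigma_0$ there. Thus $\Sigma\in S(Du)$ a.e., and $u$ is a global
solution satisfying \eqref{class}. If $\sigma$ is regular, then \eqref{A3} also
passes to the limit, and \eqref{P} shows that $u$ is smooth for $t>0$.

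\smallskip
\emph{Decay.} Let $\sigma$ be regular and $f=0$. By the identities \eqref{E1} and
\eqref{E2} below, $\|u(t)\|_{H^1}$ is non-increasing. By \eqref{E1}, Lemma
\ref{stress} (2) and \eqref{sob1}, $\|u(t)\|_2$ decays exponentially. Applying
\eqref{A3} on the intervals $[t,t+2]$, we see that every $\|u(t)\|_{H^k}$ is
bounded for large $t$. Interpolation gives the decay stated in Theorem \ref{T1}.

\smallskip
From now on $u$ is a solution as in Theorem \ref{apriori}, and the symbols $C_0$
and $C_\tau$ denote constants with the dependence described there.

\section{A priori estimates I}
We put $w=\partial_tu$ and
\[
J=\sum_{l=1}^2\int S'(Du)\,\partial_lDu:\partial_lDu\dd x,\qquad
I=\int S'(Du)\,Dw:Dw\dd x.
\]
The first estimates do not involve the maximum of the strain rate.

\begin{proposition}\label{P41}
The estimate \eqref{A1} holds, and
\begin{equation}\label{wbound}
\sup_{0\le t\le T}t^2\|w(t)\|_2^2+\int_0^Tt^2\big(I+\|w\|_4^2\big)\dd t\le C_0.
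\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P41}]
We test \eqref{P} with $u$ and with $-\Delta u$. In two dimensions
$\int(u\cdot\nabla u)\cdot\Delta u\dd x=0$, and therefore
\begin{gather}
\frac12\ddt\|u\|_2^2+\int S(Du):Du\dd x=\int f\cdot u\dd x,\label{E1}\\
\frac12\ddt\|\nabla u\|_2^2+J=\int\nabla f:\nabla u\dd x.\label{E2}
\end{gather}
These identities bound $\sup_t\|u\|_{H^1}$ and the time integrals of both
dissipation terms by $C_0$. In particular, $A=1+|Du|$ satisfies
$\|A\|_2\le C_0$. By Lemma \ref{stress} (1) and \eqref{sob1}, applied to
$v=\partial_lu$ and to $v=w$,
\begin{equation}\label{L4}
\|\nabla u\|_4^2\le C_0J,\qquad\|w\|_4^2\le C_0I.
\end{equation}
This proves \eqref{A1}.

Next, let $\Phi(E)=\int_0^{|E|}\sigma(s)\dd s$, so that $0\le\Phi(E)\le S(E):E$.
Testing \eqref{P} with $w$, we find
\[
\|w\|_2^2+2\ddt\int\Phi(Du)\dd x\le\|f-u\cdot\nabla u\|_2^2
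\le C_0\big(1+\|\nabla u\|_4^2\big).
\]
We multiply by $t$, integrate, and use \eqref{A1} to get
\begin{equation}\label{E3}
\int_0^Tt\|w\|_2^2\dd t\le C_0.
\end{equation}
Finally, we differentiate \eqref{P} in $t$ and test with $w$:
\[
\frac12\ddt\|w\|_2^2+I\le\int|\nabla u||w|^2\dd x+\|\partial_tf\|_2\|w\|_2.
\]
By \eqref{sob2} with a small $\theta$, and by \eqref{L4},
\[
\ddt\big(t^2\|w\|_2^2\big)+t^2I
\le C_0\big(1+\|\nabla u\|_4^2\big)\,t^2\|w\|_2^2+2t\|w\|_2^2+C_0.
\]
Gronwall's inequality, together with \eqref{A1}, \eqref{E3} and \eqref{L4}, gives
\eqref{wbound}.
\end{proof}

By \eqref{wbound} we can fix a time $t_1\in[\tau/2,\tau]$ with
\begin{equation}\label{t1}
\|w(t_1)\|_4\le C_\tau.
\end{equation}
We define
\[
M:=\max\Big\{4,\ \max_{[t_1,T]\times\T^2}|Du|\Big\}.
\]
The unweighted derivatives of $Du$ are controlled by powers of $M$.

\begin{proposition}\label{P42}
We have
\[
\sup_{[t_1,T]}\|\nabla Du\|_2^2\le C_\tau M^{2\beta},\qquad
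\int_{t_1}^T\|\partial_tDu\|_2^2\dd t\le C_\tau M^{\beta}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P42}]
On $[t_1,T]$ we have $S'(Du)\ge cM^{-\beta}$. The second estimate therefore
follows from \eqref{wbound}. The identity \eqref{E2} can be written as
$J=\int(w-f)\cdot\Delta u\dd x$, and $\|\Delta u\|_2^2=2\|\nabla Du\|_2^2$. Hence
\[
cM^{-\beta}\|\nabla Du\|_2^2\le J\le C_\tau\|\nabla Du\|_2,
\]
which gives the first estimate.
\end{proof}

\section{A priori estimates II}
We come to the central step.

\begin{proposition}\label{P51}
For every $p>1$ we have $M\le C_\tau$. Consequently, \eqref{A2} holds.
\end{proposition}

The proof rests on the following inequality of Kanel' type. It bounds the length
of the curve traced by the mollified strain rate, as long as this curve stays in
a set where the stress can be linearized.

\begin{lemma}\label{kanel}
Let $2<q<\infty$, and let $v=\PP v\in W^{1,\infty}(-\infty,0;L^2)$ satisfy
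\begin{equation}\label{anc}
\partial_tv=\PP(\dv\Sigma+g)\qquad(t<0).
\end{equation}
Assume that $G:=Dv$ and $\Sigma$ are bounded $\Sy$-valued functions, and that
\[
G(0)\in H^1,\qquad\partial_tG\in L^2(-\infty,0;L^2),\qquad
\|g\|:=\operatorname*{ess\,sup}_{t<0}\|g(t)\|_q<\infty.
\]
Let $\K\subset\Sy$ be compact and $\nu,\kappa,\Gamma>0$. Assume that for each
$E\in\K$ there are $\Sigma_E\in\Sy$ and a symmetric linear map $B_E$ of $\Sy$
such that
\begin{equation}\label{lin}
\nu\le B_E\le\kappa\nu,\qquad
|\Sigma-\Sigma_E-B_E(G-E)|\le\Gamma|G-E|^2\quad\text{a.e.}
\end{equation}
Then $G_r:=\phi_r*G(0)$ satisfies, for all $x\in\T^2$ and $0<R\le1$,
\begin{equation}\label{KI}
\int_0^R\mathbf 1_{\K}\big(G_r(x)\big)\,|\partial_rG_r(x)|\dd r
\le\frac{C\Gamma}{\nu}\Big(Q_1(x,R)+\frac1\nu Q_2(R)\Big)+\frac C\nu R^{1-\frac2q}\|g\|,
\end{equation}
where
\begin{align*}
Q_1(x,R)&:=\int_{\R^2}\Big(1+\frac{|y|}R\Big)^{-4}|\nabla G(0,x-y)|^2\dd y
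 \le C\|\nabla G(0)\|_2^2,\\
Q_2(R)&:=\int_0^\infty e^{-c\nu s/R^2}\,\frac{\|G(-s)-G(0)\|_2^2}{s^2}\dd s
 \le4\int_{-\infty}^0\|\partial_tG\|_2^2\dd t.
\end{align*}
Here $c$ is an absolute constant, and $C$ depends only on $\kappa$ and $q$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{kanel}]
The bound for $Q_1$ follows from periodicity, and that for $Q_2$ is Hardy's
inequality. Fix $x$, and fix $r\in(0,R]$ such that $E:=G_r(x)\in\K$. Put $B=B_E$
and
\[
N=\Sigma-\Sigma_E-B(G-E).
\]
Since $E$ and $\Sigma_E$ are constant matrices, \eqref{anc} is equivalent to
\begin{equation}\label{frozen}
\partial_tv-\PP\dv(B\,Dv)=\PP(\dv N+g).
\end{equation}
For $\xi\ne0$, let $n=\xi^\perp/|\xi|$ and $e(\xi)=(n\otimes\xi+\xi\otimes n)/2$.
Then $e(\xi)\in\Sy$ and $|e(\xi)|^2=|\xi|^2/2$. For
$\xi\in2\pi\mathbb Z^2\setminus\{0\}$, the Fourier coefficient $\hat v(t,\xi)$ is
a multiple of $n$. Hence the operator $-\PP\dv(B\,D\,\cdot\,)$ acts on $v$ as the
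scalar multiplier
\[
m(\xi)=Be(\xi):e(\xi),\qquad\frac\nu2|\xi|^2\le m(\xi)\le\frac{\kappa\nu}2|\xi|^2.
\]
As $\hat v(\cdot,\xi)$ is bounded on $(-\infty,0]$, the equation \eqref{frozen}
gives
\begin{equation}\label{duh}
\hat v(0,\xi)=\int_0^\infty e^{-sm(\xi)}(n\otimes n)
\big(i\hat N(-s,\xi)\xi+\hat g(-s,\xi)\big)\dd s.
\end{equation}

The operator $r\partial_r\phi_r*$ has the symbol $\chi(r\xi)$, where
$\chi(\xi)=\xi\cdot\nabla\hat\phi(\xi)$ is supported in $\{1/2\le|\xi|\le1\}$.
Thus \eqref{duh} yields
\[
r\partial_rG_r(x)=\int_0^\infty\big(K_s*N(-s)+H_s*g(-s)\big)(x)\dd s,
\]
where
\[
\hat K_s(\xi)=\chi(r\xi)e^{-sm(\xi)}k_2(\xi),\qquad
\hat H_s(\xi)=\chi(r\xi)e^{-sm(\xi)}k_1(\xi).
\]
The tensor-valued symbols $k_j$ do not depend on $B$. They are smooth away from
the origin and homogeneous of degree $j$. On the support of $\chi$ we have
$m/\nu\ge1/8$, and each derivative of $m/\nu$ is bounded in terms of $\kappa$.
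We substitute $\xi=\zeta/r$ in the inverse Fourier transform and integrate by
parts eight times. The powers of $\nu s/r^2$ that appear are absorbed by the
exponential, and we obtain
\[
|K_s(y)|+r^{-1}|H_s(y)|\le Cr^{-2}\exp\Big(-\frac{\nu s}{16r^2}\Big)\rho_r(y).
\]
Moreover, by \eqref{lin},
\[
|N(-s,z)|\le2\Gamma|G(0,z)-G_r(x)|^2+2\Gamma|G(-s,z)-G(0,z)|^2.
\]
We use \eqref{young} with exponent $1$ for the last term, and with exponent $q$
for $g$. This gives
\begin{equation}\label{onescale}
\begin{aligned}
r|\partial_rG_r(x)|\le{}&\frac{C\Gamma}\nu\int_{\R^2}\rho_r(y)\,|G(0,x-y)-G_r(x)|^2\dd y\\
&+C\Gamma\int_0^\infty r^{-4}\exp\Big(-\frac{\nu s}{16r^2}\Big)\|G(-s)-G(0)\|_2^2\dd s
+\frac C\nu r^{1-\frac2q}\|g\|.
\end{aligned}
\end{equation}
The map $B$ varies with $r$, but it no longer appears in \eqref{onescale}. We may
therefore integrate \eqref{onescale} with respect to $\mathrm dr/r$ over those
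$r\in(0,R]$ for which $G_r(x)\in\K$. By Lemma \ref{osc}, the first term
contributes at most $C\Gamma\nu^{-1}Q_1(x,R)$. For the second term we use
\[
\int_0^Rr^{-5}e^{-a/r^2}\dd r\le2a^{-2}e^{-a/(2R^2)}\qquad(a=\nu s/16),
\]
and find the contribution $C\Gamma\nu^{-2}Q_2(R)$ with $c=1/32$. The third term
is integrable because $q>2$. This proves \eqref{KI}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P51}]
We may assume $M>4$, so that $M=|Du(t_0,x_0)|$ for some
$(t_0,x_0)\in[t_1,T]\times\T^2$. We extend the solution to the past by freezing
it at the time $t_1$. That is, for $t\le0$ we put
\begin{equation}\label{ext}
v(t)=u\big(\max\{t_0+t,\,t_1\}\big),\qquad
g(t)=\left\{\begin{array}{ll}
(f-u\cdot\nabla u)(t_0+t)&(t_0+t>t_1),\\[3pt]
(f-u\cdot\nabla u-\partial_tu)(t_1)&(t_0+t\le t_1).
\end{array}\right.
\end{equation}
Then \eqref{anc} holds with $\Sigma=S(G)$, where $G=Dv$ satisfies $|G|\le M$.

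Let $\varepsilon=(1-\beta)/2\in(0,1/2]$ and $b=2/(1-\varepsilon)\in(2,4]$, and
fix $q=(2+b)/2$. By the Sobolev and Korn inequalities and \eqref{A1}, we have on
$[t_1,T]$
\[
\|u\cdot\nabla u\|_q\le C\|u\|_{H^1}\|Du\|_b
\le C\|u\|_{H^1}\|Du\|_2^{1-\varepsilon}M^\varepsilon\le C_0M^\varepsilon.
\]
Together with \eqref{t1}, this shows that $\|g\|\le C_\tau M^\varepsilon$. By
Lemma \ref{stress} (3), the hypothesis \eqref{lin} holds with
$\Sigma_E=S(E)$, $B_E=S'(E)$ and
\[
\K=\{M/2\le|E|\le3M/2\},\qquad\nu=cM^{p-2},\qquad\kappa=C,\qquad\Gamma=CM^{p-3}.
\]

Consider the curve $r\mapsto G_r(x_0)$. As $r\to0$ it tends to $G(0,x_0)$, which
has norm $M$. On the other hand $G_1=0$, because $G(0)$ has mean zero and
$\hat\phi$ vanishes on $2\pi\mathbb Z^2\setminus\{0\}$. Hence there is a first
$r_*\in(0,1)$ with $|G_{r_*}(x_0)-G(0,x_0)|=M/2$. For $0<r\le r_*$ the curve lies
in $\K$, and this part of it has length at least $M/2$. Lemma \ref{kanel} with
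$R=1$ and Proposition \ref{P42} now give
\[
\frac M2\le\frac{C_\tau}M\big(M^{2\beta}+M^{2-p}M^\beta\big)+C_\tau M^{2-p}M^\varepsilon.
\]
Since $2-p\le\beta$, we arrive at
\[
M^2\le C_\tau\big(M^{2\beta}+M^{(3+\beta)/2}\big).
\]
The condition $p>1$ means that $\beta<1$, so both exponents on the right are less
than $2$. Therefore $M\le C_\tau$. The remaining bounds in \eqref{A2} follow from
Propositions \ref{P41} and \ref{P42}.
\end{proof}

The same lemma, used at small scales, supplies the last assertion of Theorem
\ref{T2}.

\begin{proposition}\label{P52}
Assume \eqref{S1} and \eqref{S2}, and let $u$ be a global solution satisfying
\eqref{class} for all $0<\tau<T$. Then $Du(t_0,\cdot)$ is continuous for every
$t_0>0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P52}]
By \eqref{class}, the function $t\mapsto Du(t)$ is continuous in $L^2$ and
locally bounded in $H^1\cap L^\infty$ for $t>0$. In particular $Du(t_0)\in H^1$.
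For almost every $t_1\in(0,t_0)$, the equation holds at the time $t_1$, with
$\partial_tu(t_1)\in L^4$ and $\Sigma(t_1)\in S(Du(t_1))$ a.e. Fix such a $t_1$,
define $v$ and $g$ by \eqref{ext}, and extend $\Sigma$ in the same way as $u$.
Then \eqref{anc} holds with $q=4$. Moreover, $|G|\le M'$ for some $M'$, and
$\Sigma$ is bounded.

Let $M''=\|\phi\|_{L^1(\R^2)}M'$, so that $|G_r|\le M''$. For $\lambda>0$ put
$\K=\{\lambda\le|E|\le M''\}$. Since $S$ is of class $C^2$ away from the origin
and $\Sigma$ is bounded, \eqref{lin} holds with $B_E=S'(E)$ and with constants
depending on $\lambda$. As $R\to0$, we have $Q_2(R)\to0$ by dominated
convergence. We also have $\sup_xQ_1(x,R)\to0$. Indeed, the region
$|y|>\sqrt R$ contributes at most $CR^2\|\nabla G(0)\|_2^2$, and the remaining
part is uniformly small by the absolute continuity of the integral. Thus the
right side of \eqref{KI} tends to zero uniformly in $x$.

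Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,1]$ and
$\vartheta=1$ on $[2,\infty)$, and put $\Theta(E)=\vartheta(|E|/\lambda)E$. Then
$|\Theta(E)-E|\le2\lambda$, and $\Theta'$ is bounded and vanishes for
$|E|\le\lambda$. Hence, for $0<r',r''\le R$,
\[
|G_{r'}(x)-G_{r''}(x)|\le4\lambda
+C\int_0^R\mathbf 1_{\K}\big(G_r(x)\big)|\partial_rG_r(x)|\dd r.
\]
Letting first $R\to0$ and then $\lambda\to0$, we see that the continuous
functions $G_r$ converge uniformly as $r\to0$. Their limit is $Du(t_0)$.
\end{proof}

\section{A priori estimates III}
It remains to prove \eqref{A3} and Theorem \ref{local}. In this section $\sigma$
is regular, and all constants may depend on $\sigma$, $k$, $q$, $f$ and $T_0$.

\begin{proposition}\label{P61}
The estimate \eqref{A3} holds for every $k\ge3$.
\end{proposition}

We use an energy inequality of higher order and an elliptic estimate.

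\begin{lemma}\label{Hk}
Let $k\ge2$, $2<q<\infty$ and $\bar q=2q/(q-2)$. As long as
$\|u\|_\infty+\|Du\|_\infty\le\Lambda$, a smooth solution of \eqref{P} satisfies
\begin{equation}\label{Hkineq}
\ddt\|\nabla^ku\|_2^2+c_\Lambda\|\nabla^{k+1}u\|_2^2
\le C_\Lambda\big(1+\|\nabla Du\|_q^{\bar q}\big)\|\nabla^ku\|_2^2+C_\Lambda.
\end{equation}
The same inequality holds for the Fourier--Galerkin approximations of \eqref{P}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Hk}]
We apply a derivative $\partial^\alpha\partial_l$ of order $k$ to \eqref{P} and
test with $\partial^\alpha\partial_lu$. This is also admissible for the Galerkin
system. Write
\[
\partial^\alpha\partial_lS(Du)=S'(Du)\,\partial^\alpha\partial_lDu+R_{\alpha,l},\qquad
R_{\alpha,l}=[\partial^\alpha,S'(Du)]\,\partial_lDu.
\]
After summation, the first term yields the dissipation
$c_\Lambda\|\nabla^{k+1}u\|_2^2$. Since $1/q+1/\bar q=1/2$, the Leibniz rule and
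the Gagliardo--Nirenberg inequalities give
\begin{align*}
\|R_{\alpha,l}\|_2
&\le C\big(\|\nabla S'(Du)\|_q\|\nabla^{k-1}Du\|_{\bar q}
 +\|\nabla^{k-1}S'(Du)\|_{\bar q}\|\nabla Du\|_q\big)\\
&\le C_\Lambda\|\nabla Du\|_q\|\nabla^{k-1}Du\|_{\bar q}
\le C_\Lambda\|\nabla Du\|_q\|\nabla^ku\|_2^{1-\frac2q}\|\nabla^{k+1}u\|_2^{\frac2q}.
\end{align*}
Here we used Moser's composition estimate
$\|\nabla^{k-1}S'(Du)\|_{\bar q}\le C_\Lambda\|\nabla^{k-1}Du\|_{\bar q}$. The
convection term is $\dv(u\otimes u)$, and
$\|\nabla^k(u\otimes u)\|_2\le C\Lambda\|\nabla^ku\|_2$. Both of these
expressions are tested against derivatives of $u$ of order $k+1$, so Young's
inequality gives \eqref{Hkineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $q=4$. The norms $\|u\|_\infty$, $\|Du\|_\infty$ and $\|\nabla Du\|_4$ are
bounded by $C\|u\|_{H^3}$. Hence \eqref{Hkineq} with $k=3$ bounds the Galerkin
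approximations in $H^3$ on an interval whose length depends only on
$L,T_0,f,\sigma$. On this interval \eqref{Hkineq} is a linear differential
inequality for every $k$, so all the $H^k$ norms are bounded. A subsequence
converges to a smooth solution.
\end{proof}

\begin{lemma}\label{meyers}
For every $\Lambda>0$ there are $q\in(2,4]$ and $C_\Lambda$ such that a smooth
solution of \eqref{P} satisfies, whenever $\|Du\|_\infty\le\Lambda$,
\[
\|\nabla Du\|_q\le C_\Lambda\|\partial_tu+u\cdot\nabla u-f\|_q.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{meyers}]
Let $\Pi$ be the orthogonal projection of $L^2(\T^2;\Sy)$ onto
$\{Dv:\ v=\PP v\in H^1\}$. It is a Fourier multiplier with a smooth symbol of
degree zero, and so it is bounded on $L^4$. By the Riesz--Thorin theorem, its
norm on $L^q$ is at most $1+o(1)$ as $q\downarrow2$. Put
\[
X=\partial_lDu,\qquad h=\PP(\partial_tu+u\cdot\nabla u-f),\qquad
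Y=2D\Delta^{-1}\partial_lh.
\]
Differentiating \eqref{P}, we get $\PP\dv(S'(Du)X)=\partial_lh=\dv Y$, that is,
$\Pi(S'(Du)X)=Y$. Choose $0<a_1<a_2$ such that $a_1\le S'(E)\le a_2$ for
$|E|\le\Lambda$. Since $\Pi X=X$,
\[
X=\Pi\big((1-a_2^{-1}S'(Du))X\big)+a_2^{-1}Y.
\]
The operator norm of $1-a_2^{-1}S'(Du)$ is at most $1-a_1/a_2$ at every point.
For $q$ close to $2$, the first term on the right can therefore be absorbed in
$L^q$. The lemma follows from $\|Y\|_q\le C\|h\|_q$ and the boundedness of $\PP$
on $L^q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P61}]
Put $\tau'=\tau/2$. By \eqref{A2}, the quantity
$\|u\|_\infty+\|Du\|_\infty+\|u\cdot\nabla u\|_4$ is bounded on $[\tau',T]$. Let
$q$ be given by Lemma \ref{meyers}. The Gagliardo--Nirenberg inequality gives
\[
\|\partial_tu\|_q^{\bar q}\le C\|\partial_tu\|_2^{\bar q-2}\|\nabla\partial_tu\|_2^2.
\]
Thus, by \eqref{A2} and Lemma \ref{meyers},
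\[
\int_{\tau'}^T\|\nabla Du\|_q^{\bar q}\dd t\le C_{\tau,\sigma}.
\]
We claim that, for every $k\ge2$,
\[
\sup_{[\tau',T]}(t-\tau')^{k-2}\|\nabla^ku\|_2^2
+\int_{\tau'}^T(t-\tau')^{k-2}\|\nabla^{k+1}u\|_2^2\dd t\le C_{\tau,k,\sigma}.
\]
For $k=2$ this follows from \eqref{A2} and \eqref{Hkineq}. For $k\ge3$ we
multiply \eqref{Hkineq} by $(t-\tau')^{k-2}$. The additional term
$(k-2)(t-\tau')^{k-3}\|\nabla^ku\|_2^2$ is integrable by the claim for $k-1$, and
Gronwall's inequality gives the claim for $k$. Restricting to $[\tau,T]$, we
obtain \eqref{A3}.
\end{proof}

Propositions \ref{P41}, \ref{P51} and \ref{P61} establish Theorem \ref{apriori}.
With Section 3 and Proposition \ref{P52}, this proves Theorems \ref{T1} and
\ref{T2}.

\end{document}
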